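\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{remark*}{Remark}
\newtheorem{case}{Case}[section]

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inte}{int}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\KI}{K^2\widetilde{\times}I}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Collapsed $3$-manifolds with a lower Ricci bound]{Sufficiently collapsed $3$-manifolds with a lower Ricci bound are fibered}
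\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that closed orientable $3$-manifolds collapsing with a lower Ricci curvature bound fiber over their limit, with the same singular fibers as under a lower sectional curvature bound. This carries the Shioya--Yamaguchi description of three-dimensional collapse over to Ricci curvature. It also gives Yamaguchi's fibration theorem under a lower Ricci bound in dimension three; that statement is false in every higher dimension. As a consequence, on closed orientable $3$-manifolds of bounded diameter, a lower Ricci bound can be traded for a lower sectional bound at the cost of an arbitrarily small Gromov--Hausdorff error.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A manifold that collapses with controlled curvature is expected to fiber over its limit, with singular fibers of a few standard types. Under a lower sectional curvature bound, Yamaguchi \cite{Ya} proved this for smooth limits. In dimension three, arbitrary limits are covered by the following result. We write $\KI$ for the orientable $I$-bundle over the Klein bottle.

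\begin{thm*}[Shioya and Yamaguchi \cite{SY}]
Let $M_i$ be closed orientable $3$-manifolds with $\sec\geq-1$ that collapse to a compact space $X$, and let $i$ be large. If $\dim X=2$, then $M_i$ is a Seifert fibered space over $X$, with a solid torus attached for each component of $\partial X$ so that fibers become meridians. If $X$ is a circle, then $M_i$ is an $\Sp^2$- or $T^2$-bundle over $X$. If $X$ is an interval, then $M_i$ is a union of two pieces, each one of $D^3$, $\RP^3\setminus\inte D^3$, $D^2\times\Sp^1$ and $\KI$.
\end{thm*}

Mitsuishi and Yamaguchi \cite{MY} obtained the corresponding description of collapsing Alexandrov $3$-spaces. From it, Galaz-Garc\'ia, Guijarro and N\'u\~nez-Zimbr\'on \cite{GGN} deduced that sufficiently collapsed irreducible Alexandrov $3$-spaces are geometric. These works rest on triangle comparison, through critical point theory, Perelman's stability theorem and the soul theorem.

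None of these tools is available under a lower bound on Ricci curvature. In dimensions $n\geq4$ the conclusion fails too: Anderson \cite{An} constructed almost Ricci-flat manifolds that collapse to tori without fibering over them. Fibration theorems under a Ricci bound therefore carry extra hypotheses, typically that local universal covers do not collapse (see \cite{HKRX}, and \cite{Wa} for recent work). In dimension three, Gromov's isolation theorem \cite{Gr} and geometrization show that a manifold with $\Ric\geq-2$ and small volume is a graph manifold, but they do not relate it to the limit space. There are also volume bounds for non-geometric manifolds \cite{CS}, and results on limits of tori \cite{BNS}. Recently, Bru\`e and Deng \cite{BD} proved that two-dimensional Ricci limit spaces are topological surfaces. Here we determine how collapsing $3$-manifolds lie over their limits.

\begin{definition*}
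Let $M$ be a closed orientable $3$-manifold. A continuous surjection $p\colon M\to X$ is a \emph{standard fibration} in each of the following cases.
\begin{itemize}
\item[(i)] $X$ is a compact surface. Over its interior, $p$ is a Seifert fibration with finitely many exceptional fibers. Over a collar of each boundary circle, $p$ is equivalent to the map $D^2\times\Sp^1\to[0,1]\times\Sp^1$, $(z,\theta)\mapsto(|z|,\theta)$.
\item[(ii)] $X$ is a circle and $p$ is a bundle with fiber $\Sp^2$ or $T^2$.
\item[(iii)] $X$ is an interval and $p$ is a bundle over its interior with fiber $\Sp^2$ or $T^2$. The preimage of each closed half of $X$ is $D^3$ or $\RP^3\setminus\inte D^3$ in the first case, and $D^2\times\Sp^1$ or $\KI$ in the second.
\end{itemize}
\end{definition*}

All manifolds in the statements below are connected. Our main result is the following.

\begin{theorem}\label{T:A}
Let $M_i$ be closed orientable Riemannian $3$-manifolds with $\Ric\geq-2$ and $\vol M_i\to0$, converging in the Gromov--Hausdorff sense to a compact space $X$.
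\begin{itemize}
\item[(a)] If $X$ is not a point, then for large $i$ there are standard fibrations $p_i\colon M_i\to X$ that are $\varepsilon_i$-Gromov--Hausdorff approximations, with $\varepsilon_i\to0$. If $X$ is a surface, no exceptional fiber lies over a point that has $\RR^2$ as a tangent cone.
\item[(b)] If $X$ is a point, then for large $i$ the manifold $M_i$ is modeled on $\Sp^3$, $\Sp^2\times\RR$, $\RR^3$ or $\mathrm{Nil}$.
\end{itemize}
\end{theorem}

Part (b) follows at once from known results and is included for completeness. Part (a) contains the fibration theorem for Ricci curvature in dimension three. It also yields the Ricci analogue of the geometricity results in \cite{SY,GGN}.

\begin{corollary}\label{C:B}
In Theorem~\ref{T:A}, suppose that $X$ is a closed Riemannian manifold of positive dimension. Then, for large $i$, $M_i$ is a fiber bundle over $X$ with fiber $\Sp^1$, $\Sp^2$ or $T^2$, and the projection is an $\varepsilon_i$-approximation.
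\end{corollary}

\begin{corollary}\label{C:C}
Given $D>0$, there is $\varepsilon>0$ with the following property. A closed orientable $3$-manifold with $\Ric\geq-2$, $\diam\leq D$ and $\vol<\varepsilon$ is either modeled on a non-hyperbolic Thurston geometry, or is a connected sum of lens spaces and copies of $\Sp^2\times\Sp^1$.
\end{corollary}

Our second theorem says that, in dimension three, the two curvature conditions cannot be told apart at any fixed scale. With a lower volume bound, this follows from Simon's work on Ricci flow \cite{Si}. We need no volume bound.

\begin{theorem}\label{T:D}
Given $D,\varepsilon>0$, there is $K=K(D,\varepsilon)$ such that every closed orientable Riemannian $3$-manifold $(M,g)$ with $\Ric\geq-2$ and $\diam\leq D$ carries a metric $g'$ with
\[
\sec_{g'}\geq-K\qquad\text{and}\qquad d_{GH}\big((M,g),(M,g')\big)\leq\varepsilon.
\]
\end{theorem}

\begin{remark*}
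We treat only smooth orientable manifolds, which is the setting of \cite{SY}. The singular spaces of \cite{MY,GGN} are not covered. The preprint \cite{BD} is used only to know that a two-dimensional limit is a surface.
\end{remark*}

The proof of Theorem~\ref{T:A} replaces critical point theory with three-manifold topology. Curvature enters through the Margulis lemma \cite{KW,NZ} and through volume comparison, splitting and non-branching in covering spaces. When $X$ is a surface, an intersection argument shows that the fiber of any approximation $M_i\to X$ has infinite order in local homology. A second one shows that its divisibilities at two nearby points are coprime, and this isolates the exceptional fibers. We then assemble the fibration from embedded tori, annuli and discs of small diameter. The packing argument in Lemma~\ref{L:pack} is of a standard type (cf.\ \cite{KW}). The use of covers to exclude connected summands under a Ricci bound is also classical (cf.\ \cite{Zh}), and three-manifold topology was applied to collapse in a different way in \cite{BBBMP}.

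Section~\ref{S:prelim} lists the results that we quote, and Section~\ref{S:covers} contains three lemmas on covering spaces. Theorem~\ref{T:A} and its corollaries occupy Sections~\ref{S:outline}--\ref{S:zero}. Theorem~\ref{T:D} is proved in Section~\ref{S:sec}.

\section{Preliminaries}\label{S:prelim}

Let $M_i\to X$ be as in Theorem~\ref{T:A}.

\subsection*{Limit spaces}
The space $X$ has a well-defined essential dimension $k\leq2$ \cite{CC2,CN}. It is a point if $k=0$. It is isometric to an interval or a circle if $k=1$ \cite{KL}. It is homeomorphic to a surface, possibly with boundary, if $k=2$ \cite{BD}.

By Deng's theorem \cite{De}, minimizing geodesics do not branch in a pointed limit of complete $3$-manifolds with $\Ric\geq-2$. For incomplete manifolds we use the following standard consequence of the almost splitting theorem \cite{CC1}.

\begin{lem}\label{L:tripod}
There is $\lambda\in(0,1/10)$ with the following property. Let $B(o,10R)$, with $R\leq\lambda$, be a relatively compact ball in a $3$-manifold with $\Ric\geq-2$. Then $B(o,(1+\lambda)R)$ does not contain three points at mutual distances at least $2(1-\lambda)R$.
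\end{lem}

Indeed, otherwise a rescaled limit would contain three isometrically embedded rays from one point, any two of which form a line. This contradicts the splitting theorem.

\subsection*{Local fundamental groups}
The next statement combines the Margulis lemma of Kapovitch and Wilking \cite[Theorem 1]{KW} with the rank estimate of Naber and Zhang \cite[Theorem 2.27]{NZ}.

\begin{thm}\label{T:Marg}
Let $x_i\in M_i$ converge to $x\in X$, and let $r>0$. There is $\rho>0$ such that, for large $i$, the image of $\pi_1(B(x_i,\rho))$ in $\pi_1(B(x_i,r))$ has a finitely generated nilpotent subgroup of finite index whose Hirsch length is at most $3-k$.
\end{thm}

\subsection*{Three-manifolds}
We use the loop theorem, the sphere theorem and Perelman's geometrization theorem \cite{MT}, together with the following consequences (see \cite{He}). All $3$-manifolds are orientable.

\begin{itemize}
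\item[(M1)] A closed orientable surface in a $3$-manifold $\Omega$ can be compressed to a homologous union of spheres and $\pi_1$-injective surfaces. The group of each new component maps into a conjugate of the image in $\pi_1(\Omega)$ of the group of an old component.
\item[(M2)] A connected codimension zero submanifold with $\pi_1$-injective frontier is $\pi_1$-injective.
\item[(M3)] A compact connected $3$-manifold with virtually nilpotent fundamental group, whose boundary is a non-empty union of tori, is $D^2\times\Sp^1$, $T^2\times I$ or $\KI$.
\item[(M4)] If $\pi_1(\Omega)$ has torsion, then some sphere in $\Omega$ bounds a compact submanifold that is not a ball.
\item[(M5)] Suppose two disjoint simple closed curves in $\partial\Omega$ are freely homotopic in $\Omega$ and not null-homotopic. Then they bound an embedded annulus \cite{SW}.
\end{itemize}

\section{Covering spaces of collapsing manifolds}\label{S:covers}

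Assume that $k\in\{1,2\}$, and fix a smooth structure on $X$. Since $X$ is a compact manifold, there are smooth maps $f_i\colon M_i\to\inte X$ that are $o(1)$-Gromov--Hausdorff approximations. We drop the index and write $f\colon M\to X$.

\emph{Subsets of $X$ do not depend on $i$, except for small perturbations making them transverse to $f$. Statements about $M$ are asserted for all large $i$.}

A subset of $M$ \emph{lies over} $U$ if $f$ maps it into $U$. We write $U\Subset V$ if $\overline U\subset V$. A \emph{disc} is the interior of a smooth closed disc in $\inte X$. A \emph{cell} is a disc or a standard half-disc neighborhood of a point of $\partial X$.

Points of $M$ with nearby images are joined by geodesics of small length. So every path in $X$ can be followed by a path in $M$ with uniformly close image. Let $K$ be a compact subset of a connected open set $U$. Then any two points over $K$ are joined by a path that lies over a fixed compact subset of $U$ and has length bounded independently of $i$. Thus one component of $f^{-1}(U)$ contains $f^{-1}(K)$. We call it $\wh U$. For $U\subset V$ we put
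\[
G(U,V)=\operatorname{Im}\big(\pi_1(\wh U)\to\pi_1(\wh V)\big).
\]

Subdividing a null-homotopy and lifting its vertices gives the following fact. Here a loop is \emph{short} if its length is at most $\delta_i$, for a suitable fixed sequence $\delta_i\to0$.

\begin{itemize}
\item[($*$)] Let $U\Subset V$. A loop in $\wh U$ whose image is null-homotopic in $U$ is homotopic in $\wh V$ to a product of loops $a\gamma a^{-1}$, where $\gamma$ is short and the path $a$ lies over a fixed compact subset of $V$.
\end{itemize}

\begin{lem}\label{L:pack}
Let $W\subset U\Subset V$ be non-empty connected open sets, with $U$ simply connected. There is an integer $\ell\geq1$, independent of $i$, such that $\ell$ times the image of $H_1(\wh U)$ in $H_1(\wh V)$ lies in the image of $H_1(\wh W)$. In particular, a class in $H^1(\wh V;\QQ)$ that vanishes on $\wh W$ also vanishes on $\wh U$.
\end{lem}

\begin{proof}
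By ($*$), it suffices to consider a short loop $\gamma$ based at a point $p$ over a fixed compact subset of $V$. Choose $q\in M$ and a fixed $\rho>0$ with $B(q,\rho)\subset\wh W$. Join $p$ to $q$ by a path of length at most $L$ that lies over a compact set $K\subset V$, with $L$ and $K$ independent of $i$. Lift this path to a path from $\tilde p$ to $\tilde q$ in the universal cover of $\wh V$.

Let $K'\subset V$ be a compact neighborhood of $K$. Bishop--Gromov comparison applies to all balls of a fixed small radius in the cover that are centered over $K'$. By iteration, the endpoints of the paths from $\tilde p$ that lie over $K'$ and have length at most $L+1$ can be covered by $C$ balls of radius $\rho/2$, with $C$ independent of $i$.

Since $\gamma$ is short, the points $\gamma^j\tilde q$, $0\leq j\leq C$, are such endpoints. Two of them lie in the same ball. So, for some $1\leq j\leq C$, the class $j[\gamma]$ is represented by a loop in $B(q,\rho)$. Take $\ell=C!$.
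\end{proof}

\begin{lem}\label{L:sep}
Let $X$ be a surface and let $U\Subset V$ be cells. Every closed connected orientable surface $\Sigma\subset M$ lying over $U$ separates $M$, and one of its sides lies over $V$.
\end{lem}

We call this side the \emph{inside} of $\Sigma$.

\begin{proof}
Choose cells $U\Subset U_1\Subset U_2\Subset V$ with $U_2\setminus\overline U$ connected. Intersection with $\Sigma$ defines a cohomology class that vanishes on loops over $U_2\setminus\overline U$. By Lemma~\ref{L:pack}, it vanishes on $\wh U_2$.

Suppose that some loop in $M$ crosses $\Sigma$ exactly once. If it leaves $f^{-1}(U_1)$, replace the part between its first exit and its last return by a path over $U_2\setminus\overline U$. We obtain a loop in $\wh U_2$ that crosses $\Sigma$ once, which is impossible. So $\Sigma$ separates. Since $X\setminus V$ is connected, $f^{-1}(X\setminus V)$ lies on one side of $\Sigma$.
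\end{proof}

\begin{lem}\label{L:ball}
Let $X$ be a surface. Every $x\in X$ has a neighborhood $V$ such that every compact connected $3$-submanifold of $M$ that lies over $V$ and is bounded by a sphere is a ball. In particular, $\pi_1(\wh W)$ is torsion-free for every $W\subset V$.
\end{lem}

\begin{proof}
Otherwise, along a subsequence, there are submanifolds $Q_i$ bounded by spheres, with $\pi_1(Q_i)\neq1$ and $x_i\in Q_i\subset B(x_i,r_i)$, where $x_i\to x$ and $r_i\to0$. Let $M_i'$ be the regular cover of $M_i$ defined by the retraction
\[
\pi_1(M_i)=\pi_1(Q_i)*\pi_1(M_i\setminus Q_i)\to\pi_1(Q_i).
\]
The preimage of $M_i\setminus Q_i$ consists of disjoint sheets, which the deck group permutes freely. Fix a lift $\tilde x_i$ of $x_i$. Every loop in $Q_i$ is a product in $M_i$ of loops at $x_i$ of length at most $3r_i$. So some deck transformation $\gamma_i\neq1$ moves $\tilde x_i$ by at most $3r_i$.

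As $X$ is a surface, we can choose $y\neq x$ and distinct points $z,z'$ with $d(x,z)=d(x,z')>0$. Approximate them by $y_i,z_i,z_i'\in M_i$. Lift a shortest path from $x_i$ to $y_i$ starting at $\tilde x_i$, and call its endpoint $\tilde y_i$.

The lifts of a shortest path from $x_i$ to $z_i$ that start at $\tilde x_i$ and at $\gamma_i\tilde x_i$ end in different sheets. So one of the two endpoints, $\tilde z_i$, is not in the sheet of $\tilde y_i$. Every path from $\tilde y_i$ to $\tilde z_i$ passes over $Q_i$, and hence has length at least $d(y,x)+d(x,z)-o(1)$. The same applies to $z'$.

In a pointed limit of $(M_i',\tilde x_i)$ we obtain two minimizing geodesics of equal length with a common initial segment, ending over $z$ and $z'$ respectively. This contradicts non-branching. The last assertion follows from (M4).
\end{proof}

\section{Outline of the proof of Theorem \ref{T:A}}\label{S:outline}

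To prove part (a), it suffices to fix $\varepsilon>0$ and to show that every subsequence has a further subsequence along which there are standard fibrations $p$, with exceptional fibers as stated, such that $d(p,f)\leq\varepsilon$. We may therefore pass to subsequences freely. The cases $k=2,1,0$ are treated in Sections~\ref{S:two}, \ref{S:one} and \ref{S:zero}.

Corollary~\ref{C:B} is immediate from the theorem. For Corollary~\ref{C:C}, Gromov's compactness theorem reduces the claim to the manifolds listed in Theorem~\ref{T:A}. Closed Seifert manifolds, sphere and torus bundles over the circle, and the unions in case (iii) of the definition all carry non-hyperbolic geometries \cite{Sc}. Finally, suppose that the base is a surface with boundary. Proper arcs then have spheres as preimages. Cutting the base along such arcs into discs with at most one exceptional point exhibits $M$ as a connected sum of lens spaces and copies of $\Sp^2\times\Sp^1$.

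\section{Two-dimensional limit space}\label{S:two}

Throughout this section $X$ is a surface.

\subsection*{The fiber class}
Orient $M$ and a disc $V$. The preimage of a regular value of $f$ in $V$ is then a $1$-cycle. Any two such cycles are homologous, through the preimage of an arc. We write $h$ for their class. It can be represented over any prescribed open subset of $V$.

\begin{lem}\label{L:h}
For every disc $V$, the class $h$ has infinite order in $H_1(\wh V)$.
\end{lem}

\begin{proof}
Choose discs $V\Subset V_1\Subset V_2$ and an arc $a$, transverse to $f$, that runs radially from a regular value $y\in V$ to a point outside $\overline V_2$. Suppose that $n f^{-1}(y)=\partial C$ for some $n\neq0$ and some $2$-chain $C$ in $\wh V$. With a suitable orientation, $nf^{-1}(a)-C$ has no boundary in $\wh V_2$. Intersection with it therefore defines a class in $H^1(\wh V_2)$.

This class vanishes over a small disc in $V_1\setminus(\overline V\cup a)$. It takes the value $\pm n$ on a loop that follows a circle around $\overline V$ in $V_1$. This contradicts Lemma~\ref{L:pack}.
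\end{proof}

\begin{lem}\label{L:local}
Let $x\in X$ and let $V$ be a sufficiently small cell containing $x$. There is a cell $U$ with $x\in U\Subset V$ such that $G(U,V)\cong\ZZ$ if $x\in\inte X$, and $G(U,V)=1$ if $x\in\partial X$.
\end{lem}

\begin{proof}
For small $U$, the group $G(U,V)$ is virtually cyclic by Theorem~\ref{T:Marg} and torsion-free by Lemma~\ref{L:ball}. So it is trivial or infinite cyclic. At an interior point it is non-trivial, by Lemma~\ref{L:h}.

Let $x\in\partial X$ and take a cell $U_0$ with $x\in U_0\Subset U$. By the interior case, there are discs $W\Subset W'\Subset U_0$ with $G(W,W')\cong\ZZ$. Every class in $H_1(\wh W)$ has a non-zero multiple that equals a multiple of $h$ in $H_1(\wh W')$. Since $f$ misses $\partial X$, the preimage of an arc from $W$ to $\partial X$ shows that $h=0$ in $H_1(\wh U)$. By Lemma~\ref{L:pack}, the image of $H_1(\wh U_0)$ in $H_1(\wh U)$ is torsion. As $G(U,V)$ is torsion-free and abelian, it follows that $G(U_0,V)=1$.
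\end{proof}

\subsection*{Exceptional points}
The next three lemmas are local. We work inside a disc $V_*$ and use Lemma~\ref{L:h} to choose
\[
\varphi\in H^1(\wh V_*;\QQ)\qquad\text{with}\qquad\varphi(h)=1.
\]
Call discs $U\Subset V\Subset V_*$ a \emph{cyclic pair} if $G(U,V)\cong\ZZ$. For such a pair, $\varphi$ maps $G(U,V)$ isomorphically onto $m(U)^{-1}\ZZ$ for some integer $m(U)\geq1$. Equivalently, $h$ is $m(U)$ times a generator of the image of $H_1(\wh U)$ in $H_1(\wh V)$. If $W\subset U$ is a disc, then $(W,V)$ is a cyclic pair and $m(W)$ divides $m(U)$.

\begin{lem}\label{L:coprime}
Let $(U,V)$ be a cyclic pair.
\begin{itemize}
\item[(i)] Let $(W_1,W_1')$ and $(W_2,W_2')$ be cyclic pairs such that $W_1',W_2'\Subset U$ have disjoint closures. Then $m(W_1)$ and $m(W_2)$ are coprime.
\item[(ii)] The number $m(U)$ is bounded independently of $i$.
\end{itemize}
\end{lem}

\begin{proof}
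(i) Put $m_j=m(W_j)$ and $d=\gcd(m_1,m_2)$. Choose cycles $\alpha_j$ in $\wh W_j$ with $m_j\alpha_j=h$ in $H_1(\wh W_j')$. Take the preimage of an arc in $U$ from $W_2$ to $W_1$, and add chains in $\wh W_1'$ and $\wh W_2'$. This gives a $2$-chain $F$ with
\[
\partial F=m_1\alpha_1-m_2\alpha_2.
\]
The cycles $(m_j/d)\alpha_j$ both lie in the image of $H_1(\wh U)$ in $H_1(\wh V)$, on which $\varphi$ is injective. Both have $\varphi$-value $1/d$. So there is an integral chain $C$ in $\wh V$ with $\partial C=(m_1/d)\alpha_1-(m_2/d)\alpha_2$, and $F-dC$ is a cycle in $\wh V$.

Let $\sigma$ be a loop in $M$ that follows a circle in $U$ separating $\overline W_1'$ from $\overline W_2'$. Then $\sigma\cdot F=\pm1$, so
\[
\sigma\cdot(F-dC)\equiv\pm1\pmod d.
\]
On the other hand, intersection with $F-dC$ vanishes on loops over $X\setminus\overline V$. Lemma~\ref{L:pack}, applied to discs slightly larger than $V$, shows that it vanishes on $\sigma$. Hence $d=1$.

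(ii) Fix two pairs as in (i). By Lemma~\ref{L:pack}, there is an $\ell$ independent of $i$ such that $\ell/m(U)$ lies in $m_1^{-1}\ZZ\cap m_2^{-1}\ZZ=\ZZ$.
\end{proof}

Pass to a subsequence along which $m(U)$ is constant for each $U$ in a countable base of such discs. For $x\in\inte X$, let $m(x)$ be the common value of $m(U)$ for all sufficiently small discs $U\ni x$. We call $x$ \emph{exceptional} if $m(x)>1$.

If $y\neq x$ is close to $x$, then $m(y)$ divides $m(x)$. By Lemma~\ref{L:coprime}, $m(y)$ is also coprime to $m(x)$, so $m(y)=1$. Thus \emph{every compact subset of $\inte X$ contains only finitely many exceptional points}.

\begin{lem}\label{L:transport}
Let $U\Subset V\Subset V_*$ be connected open sets, and suppose that $V$ contains no exceptional point. There is a central element $\eta\in G(U,V)$ with $\varphi(\eta)=1$, whose powers include all loops in $\wh U$ with image null-homotopic in $U$. Its free homotopy class in $\wh V$ is represented over every open subset of $U$.
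\end{lem}

\begin{proof}
Let $K\subset V$ be a compact neighborhood of the set in ($*$). Take finitely many cyclic pairs $(W,W')$, with $W'\Subset V$ and $m(W)=1$, such that the discs $W$ cover $K$. Take a second such family $(w,w')$, so fine that whenever $w_1$ meets $w_2$, the union $w_1'\cup w_2'$ lies in one of the discs $W$.

For $p\in\wh w$, let $\eta_p\in\pi_1(\wh V,p)$ be the image of the generator of $G(w,w')$ on which $\varphi=1$. It does not depend on $w$, because two choices give elements of some $G(W,W')$ with the same $\varphi$-value. So transport along paths over $K$ carries the elements $\eta_p$ to one another. Every short loop at $p$ is a power of $\eta_p$. The lemma now follows from ($*$).
\end{proof}

\subsection*{Vertical tori}
Let $D\subset V_*$ be a closed disc, and let $A\Subset A^+\Subset V_*$ be open annular neighborhoods of $\partial D$. Fix $x\in D\setminus\overline{A^+}$, and suppose that $D\cup\overline{A^+}$ contains no exceptional point other than possibly $x$. Let $\psi$ be the winding number around $x$, pulled back by $f$. Call an embedded torus $T\subset\wh A$ \emph{vertical} if $(\varphi,\psi)$ is injective on $H_1(T)$.

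\begin{lem}\label{L:tori}
Vertical tori exist. The inside $Q$ of any vertical torus is a solid torus such that
\[
f^{-1}(D\setminus A^+)\subset Q\subset f^{-1}(D\cup A^+),
\]
and $\varphi=\pm1/m(x)$ on its core. If $Q'$ is obtained in the same way from a disc around $x$ and annuli contained in $D\setminus\overline{A^+}$, then $Q\setminus\inte Q'\cong T^2\times I$.
\end{lem}

\begin{proof}
Let $A_1\Subset A_2$ be annuli around $x$ that contain no exceptional point. By Lemma~\ref{L:transport}, $G(A_1,A_2)$ is generated by the central element $\eta$ and a loop of winding number one. Since $(\varphi,\psi)(\eta)=(1,0)$, we get
\begin{equation}\label{E:Z2}
G(A_1,A_2)\cong\ZZ^2.
\end{equation}

On the surface $f^{-1}(\partial D)$, the class $\psi$ is Poincar\'e dual to a fiber of $f$. So $\varphi\cup\psi$ evaluates on this surface to $\pm\varphi(h)\neq0$. Compress the surface in $\wh A$. By (M1) and \eqref{E:Z2}, the result is a union of spheres and tori. The class $\varphi\cup\psi$ is non-zero on some component, and this component is a vertical torus.

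Now let $T$ be any vertical torus. By Lemma~\ref{L:sep}, its inside $Q$ lies over $D\cup A^+$. The set $f^{-1}(D\setminus A^+)$ lies on one side of $T$. If it were disjoint from $Q$, then $\varphi\cup\psi$ would extend over $Q$, and so would vanish on $T$. Hence it lies in $Q$.

The region $P=Q\setminus\inte Q'$ lies in $\wh A_1$ for some annuli $A_1\Subset A_2$ as in \eqref{E:Z2}. The classes $\varphi$ and $\psi$ show that both boundary tori of $P$ are $\pi_1$-injective in $\wh A_2$. By (M2), $\pi_1(P)$ embeds in $\ZZ^2$. By (M3), $P\cong T^2\times I$.

Finally, choose a cyclic pair $(W,W')$ around $x$ with $m(W)=m(x)$, and then $Q'$, so that
\[
Q'\subset\wh W\subset\wh W'\subset Q.
\]
The isomorphism $\pi_1(Q')\to\pi_1(Q)$ factors through $G(W,W')\cong\ZZ$. So $Q$ is a solid torus by (M3), and $\varphi(\pi_1(Q))=m(x)^{-1}\ZZ$.
\end{proof}

\subsection*{The fibration over the interior}
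Put $X_0=X$ if $X$ is closed. Otherwise, let $X_0$ be the complement of a thin open collar, with no exceptional point on $\partial X_0$. Triangulate $X_0$ with mesh less than $\delta$, where $\delta$ is so small that a neighborhood of the star of each triangle lies in a disc. This disc serves as $V_*$ for the constructions near that triangle. Arrange that the exceptional points lie in the interiors of distinct triangles.

Choose small discs $D_u$ around the vertices and thin discs $E_e$ around the edges, away from the exceptional points, as follows.
\begin{itemize}
\item If $e\neq e'$ share the vertex $u$, then $E_e\cap E_{e'}\Subset D_u$.
\item Apart from these overlaps and those of $E_e$ with the discs at its endpoints, all the closures are disjoint.
\end{itemize}

\smallskip
\noindent\emph{Vertices.} Apply Lemma~\ref{L:tori} with thin annuli around $\partial D_u$. We get a solid torus $N_u$ whose interior contains the preimages of the overlaps $E_e\cap E_{e'}$ at $u$. Apply it also to two much smaller discs. We get solid tori
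\[
f^{-1}(u)\subset n_u\subset n_u^+\subset N_u,
\]
where $n_u^+$ lies over $\bigcap_{e\ni u}E_e$ and $n_u^+\setminus\inte n_u\cong T^2\times I$. On the cores of all these solid tori, $\varphi=\pm1$.

\smallskip
\noindent\emph{Edges.} Let $e=uv$. Choose a disc in $E_e$ that avoids $f(n_u\cup n_v)$ and runs from the region between the two small annuli at $u$ to the corresponding region at $v$. Lemma~\ref{L:transport}, applied to this disc, gives a loop in $n_u^+\setminus n_u$ and a loop in $n_v^+\setminus n_v$, both with $\varphi=1$. They are freely homotopic in $f^{-1}(E_e)\setminus(n_u\cup n_v)$.

Using the product structures, homotope these loops into $\partial n_u$ and $\partial n_v$. Their classes there are primitive, because $\varphi$ is integral on these tori. So we may take them to be simple. By (M5), they bound an embedded annulus
\[
A_e\subset f^{-1}(E_e)\setminus\inte(n_u\cup n_v).
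\]
Different annuli meet only inside the solid tori $N_u$. Make the annuli transverse to the tori $\partial N_u$.

Suppose that some intersection circle is inessential in $\partial N_u$. Choose one that is innermost there, and let it belong to $A_e$. It has $\varphi=0$, so it bounds a disc in $A_e$. Replace this disc by the innermost disc in $\partial N_u$, pushed off slightly. This lowers the number of circles. The annuli remain embedded, and remain pairwise disjoint outside the $N_u$. Each $A_e$ still lies over a small neighborhood of $e\cup D_u\cup D_v$.

After finitely many such steps, all intersection circles are essential in the tori $\partial N_u$. They are then essential in the annuli too. Indeed, $\varphi$ and the winding number around $u$ are both defined on $A_e\cup\partial N_u$, and together they are injective on $H_1(\partial N_u)$. So $A_e$ contains a subannulus that joins $\partial N_u$ to $\partial N_v$ and has interior disjoint from $N_u\cup N_v$. From now on, $A_e$ denotes this subannulus.

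The annuli $A_e$ are now pairwise disjoint. Their boundary curves have $\varphi=\pm1$, so they are longitudes of the solid tori $N_u$. Give each $N_u$ a product fibration by circles in which these curves are fibers. Extend the fibration over each $A_e$.

\smallskip
\noindent\emph{Triangles.} Let $F$ be a triangle. For each vertex $u$ of $F$, join the boundary curves of the two annuli $A_e$ with $u\in e\subset F$ by a fibered annulus through the interior of $N_u$. Together with the three annuli $A_e$, these form an embedded closed surface $T_F$. It is a torus, because the condition $\varphi=1$ orients its fibers coherently.

The torus $T_F$ lies over a thin annulus around $\partial F$. Its fibers have $(\varphi,\psi)=(1,0)$, and a transversal loop has $\psi=\pm1$. So it is vertical. By Lemma~\ref{L:tori}, its inside $Q_F$ is a solid torus lying over a small neighborhood of $F$.

If $e'$ is not an edge of $F$, then $A_{e'}$ misses $T_F$ and has an end outside $Q_F$. Hence it misses $Q_F$. Therefore
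\[
P_F=\overline{Q_F\setminus\textstyle\bigcup_uN_u}
\]
is a solid torus whose interior is a component of the complement of $\bigcup N_u\cup\bigcup A_e$. Its boundary consists of the three annuli $A_e$ and one fibered annulus in each of the three tori $\partial N_u$. By Lemma~\ref{L:tori}, a fiber on $\partial P_F$ is homotopic to $\pm m$ times the core of $P_F$. Here $m=m(x)$ if $F$ contains an exceptional point $x$, and $m=1$ otherwise. So the fibration extends to a Seifert fibration of $P_F$, whose core has order $m$.

Distinct triangles give pieces with disjoint interiors. In particular, two adjacent triangles use opposite sides of their common annulus. The pieces therefore fit together in the same pattern as the triangulation. Putting
\[
M_0=\bigcup N_u\cup\bigcup P_F,\qquad X_0'=X_0\cup\bigcup\overline D_u,
\]
we obtain a Seifert fibration $p\colon M_0\to X_0'$. It maps $N_u$ onto $\overline D_u$, and $P_F$ onto the part of $F$ outside the vertex discs. We place each exceptional fiber over the corresponding exceptional point. By construction, $d(p,f)\leq3\delta$. If $X$ is closed, then $M_0$ has no boundary, so $M_0=M$.

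\subsection*{$X$ has boundary}
We now specify the order of the choices. On each component of $\partial X$, choose at least three cyclically ordered points $z_j$. Take them so close together that each arc between consecutive points lies in a cell $Y_j\Subset Y_j'$, where $Y_j'$ is a cell of diameter less than $\varepsilon/4$ to which Lemma~\ref{L:ball} applies.

By Lemma~\ref{L:local}, there are cells
\[
z_j\in U_j\Subset V_j\Subset V_j^+\subset Y_{j-1}\cap Y_j
\]
with $G(U_j,V_j)=1$ and with the $V_j^+$ pairwise disjoint. Then choose the collar thin compared with all these cells, and $\delta$ smaller still. Construct $M_0$ as above.

The boundary of $M_0$ lies over a small neighborhood of $\partial X$, so $M\setminus M_0$ does too. Thus each boundary circle $c$ of $X_0'$ gives a torus $T=p^{-1}(c)$ that bounds a component $Q$ of $M\setminus\inte M_0$.

Choose an arc $a_j\subset c$ such that
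\[
T\cap f^{-1}(V_j)\subset p^{-1}(a_j)\subset f^{-1}(V_j^+).
\]
Some regular fiber in $\inte M_0$ lies in $\wh U_j$, so it bounds a singular disc in $\wh V_j$. Make this disc transverse to $T$, and remove the intersection circles that are null-homotopic in the annulus $p^{-1}(a_j)$. A regular fiber has infinite order in $\pi_1(M_0)$, since $M_0$ is a Seifert manifold with boundary. Hence some circle remains, and an innermost one bounds a singular disc in $Q$ rather than in $M_0$. By the loop theorem, there is an embedded disc $\Delta_j\subset Q$ that lies over $V_j^+$ and whose boundary is a fiber over $a_j$.

The discs $\Delta_j$ and $\Delta_{j+1}$, together with the fibered annulus between them, form a sphere lying over $Y_j$. By Lemmas~\ref{L:sep} and \ref{L:ball}, its inside is a ball $B_j$ lying over $Y_j'$. The connected set $\inte M_0$ is on the other side of this sphere, and so are the remaining discs. Hence the balls $B_j$ lie in $Q$, have disjoint interiors, and fill $Q$.

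Thus $Q\cong D^2\times\Sp^1$, with the fibers of $T$ as meridians and the $\Delta_j$ as meridian discs. Extend $p$ over $Q$ by the standard map onto the collar, sending $B_j$ into $Y_j$. We obtain a standard fibration with $d(p,f)\leq\varepsilon$.

\subsection*{Regular points are not exceptional}
Suppose that $(r_n^{-1}X,x)\to\RR^2$ for some $r_n\to0$, and that $x$ is an interior point with $m=m(x)>1$. Choose a small disc $U\ni x$ with $m(U)=m$ and no other exceptional point. The class $\varphi$ modulo $\ZZ$ defines a connected $m$-fold cyclic cover of $\wh U$.

Let $c$ be a shortest path from $x$ to $X\setminus U$. For large $n$, there are points $y_n$ with $d(x,y_n)=r_n$ and $d(y_n,c)\geq r_n/2$. The set $U\setminus c$ is simply connected and has no exceptional point. By Lemma~\ref{L:transport}, for fixed $n$ and large $i$, the class $\varphi$ is integral on loops over $B(y_n,r_n/4)$. So non-trivial deck transformations move points over $y_n$ by at least $r_n/8$.

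Rescale the covers by $r_n^{-1}$ and let $i=i(n)$ grow fast enough. A subsequence converges to a connected space $Y$ with an effective isometric action of $\ZZ_m$ such that $Y/\ZZ_m=\RR^2$. Lines in $\RR^2$ lift to lines in $Y$. The splitting theorem \cite{CC1} gives $Y=\RR^2\times Y'$, where $Y'$ is a single orbit. As $Y'$ is finite and connected, it is a point. So the action is trivial, which is a contradiction. This proves Theorem~\ref{T:A} when $k=2$.

\section{One-dimensional limit space}\label{S:one}

Now $X$ is an interval or a circle. Let $J\Subset J'$ be open intervals with closures in $\inte X$. A \emph{cross-section} over $J$ is a closed connected orientable surface over $J$ that has non-zero intersection number with a path in $\wh J'$ running from the left of $J$ to its right.

By Lemma~\ref{L:pack}, such a surface has zero intersection number with all loops in $\wh J'$. So it separates the left end of $\wh J'$ from the right end. Cross-sections over disjoint intervals therefore cobound compact regions.

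Every $J$ carries a cross-section that is a sphere or a torus. To see this, use Theorem~\ref{T:Marg} to choose $J_0\Subset J$ with $G(J_0,J)$ virtually nilpotent. Then compress in $\wh J$ the preimage of a regular value in $J_0$, and apply (M1).

Pass to a subsequence so that each interval in a countable base carries a spherical cross-section either for all large $i$ or for none. Call $t\in\inte X$ \emph{spherical} if every interval around $t$ carries one. The spherical points form a closed subset of $\inte X$.

\begin{lem}\label{L:prod}
Let $I\subset\inte X$ be a compact interval with no spherical point. Then every sufficiently short subinterval carries a toral cross-section. Any two toral cross-sections over sufficiently short disjoint closed subintervals cobound $T^2\times[0,1]$.
\end{lem}

\begin{proof}
By compactness, every sufficiently short subinterval lies in one of finitely many intervals $J_0\Subset J$ such that $J$ carries no spherical cross-section and $G(J_0,J)$ is virtually nilpotent. A toral cross-section over $J_0$ is $\pi_1$-injective in $\wh J$, since compressing it would give a spherical one. By (M2) and (M3), two such tori over disjoint subintervals of $J_0$ cobound a product. The general case follows by inserting intermediate cross-sections.
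\end{proof}

\begin{lem}\label{L:neck}
Let $R\leq\lambda$ and $\delta<\lambda R/100$, and let $[t-11R,t+11R]$ be an interval in $\inte X$. Let $\Omega\subset M$ be a compact connected submanifold containing its preimage. Let $P\subset\Omega$ be a connected region over $(t-\delta,t+\delta)$. If a homomorphism defined on $\pi_1(\Omega)$ is trivial on all loops over $(t-11R,t-\delta)$, then it is trivial on $\pi_1(P)$.
\end{lem}

\begin{proof}
Suppose not, and consider the cover of $\Omega$ defined by the kernel. Fix a point $o$ of the cover above $P$. As in Lemma~\ref{L:ball}, some deck transformation $\gamma\neq1$ moves $o$ by at most $7\delta$. Choose points $a$ and $b$ of the cover over approximately $t-R$ and $t+R$, both within $R+2\delta$ of $o$.

The part of $\Omega$ over $(t-11R,t-\delta)$ is evenly covered, and $a$ and $\gamma a$ lie in different sheets. Hence $d(a,\gamma a)\geq2R-3\delta$. The distances from $a$ and $\gamma a$ to $b$ are at least $2R-o(1)$. So the points $a,\gamma a,b$ contradict Lemma~\ref{L:tripod}.
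\end{proof}

We claim that either all interior points of $X$ are spherical or none is. Otherwise, after reversing the orientation of $X$ if necessary, there is a spherical point $t$ such that $(t,t+20R)$ contains no spherical point, for some small $R$. Take $\delta$ as in Lemma~\ref{L:neck}. Choose a spherical cross-section $S$ very near $t$, and toral cross-sections $T_1$ near $t+\delta/2$ and $T_2$ near $t+15R$.

Let $P$ be the region between $S$ and $T_1$. Let $\Omega$ be the region between $T_2$ and a cross-section near $t-15R$. By Lemma~\ref{L:prod}, the part of $\Omega$ to the right of $S$ is $P$ with a collar attached. Since $S$ is a sphere, there is a retraction $\pi_1(\Omega)\to\pi_1(P)$ that kills all loops to the left of $S$. But $\pi_1(P)\neq1$, because $P$ has a torus boundary component. This contradicts Lemma~\ref{L:neck} and proves the claim.

Choose cross-sections near finitely many consecutive points of $X$. If $X$ is an interval, place the outermost ones at a small distance $\delta_0\ll\varepsilon$ from the endpoints. We call the two regions beyond them the \emph{caps}. Take the spacing $\delta$ of the points much smaller than $\lambda\delta_0$, or than $\lambda\varepsilon$ if $X$ is a circle.

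\begin{case}[Every interior point is spherical]
Take all the cross-sections to be spheres. If $P$ is a region between consecutive ones, then $\pi_1(P)$ is a free factor of $\pi_1(M)$. Apply Lemma~\ref{L:neck} with $\Omega=M$ to the retraction onto this factor. It gives $\pi_1(P)=1$, so $P\cong\Sp^2\times[0,1]$.

Let $P$ be a cap and suppose that $|\pi_1(P)|\geq3$. Consider the cover of $M$ defined by $\pi_1(M)\to\pi_1(P)$. Its deck group is generated by elements that move a point $o$ above $P$ by at most $4\delta_0$. Hence three distinct elements move $o$ by at most $8\delta_0$. The complement of $P$ is evenly covered. Fix a small $R$, independent of $\delta_0$. If $\delta_0\ll\lambda R$, three corresponding lifts of a point at distance $R$ from $P$ contradict Lemma~\ref{L:tripod}. So $|\pi_1(P)|\leq2$, and $P$ is $D^3$ or $\RP^3\setminus\inte D^3$.
\end{case}

\begin{case}[No interior point is spherical]
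Take all the cross-sections to be tori. By Lemma~\ref{L:prod}, the regions between consecutive ones are products.

Let $P$ be the cap at the endpoint $0$. Fix a small $r>0$. By Theorem~\ref{T:Marg}, we may assume $\delta_0$ is so small that $G([0,2\delta_0),[0,r))$ is virtually nilpotent. Let $P'$ be the region bounded by a toral cross-section near $2r$. By Lemma~\ref{L:prod}, the inclusion $P\subset P'$ is a homotopy equivalence. The induced isomorphism factors through the group above, so $\pi_1(P)$ is virtually nilpotent. By (M3), $P$ is $D^2\times\Sp^1$ or $\KI$.
\end{case}

In both cases, map each product region onto the corresponding subinterval of $X$. Each cap is the mapping cylinder of a map from its boundary to a point, $\RP^2$, $\Sp^1$ or $K^2$. Map it onto the end interval by the cylinder coordinate. The result is a standard fibration $p$ with $d(p,f)\leq\varepsilon$.

\section{Zero-dimensional limit space}\label{S:zero}

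If $X$ is a point, then $\pi_1(M_i)$ is virtually nilpotent for large $i$, by Theorem~\ref{T:Marg}. By geometrization, $M_i$ is then modeled on $\Sp^3$, $\Sp^2\times\RR$, $\RR^3$ or $\mathrm{Nil}$. The proof of Theorem~\ref{T:A} is complete. \hfill$\square$

\section{From Ricci to sectional curvature}\label{S:sec}

Suppose that Theorem~\ref{T:D} fails for some $D$ and $\varepsilon$. Let $M_i$ be a counterexample for $K=i$, and pass to a subsequence converging to a space $X$. It suffices to find, along a further subsequence, metrics on $M_i$ with a uniform lower sectional curvature bound that are within $\varepsilon/2$ of $X$.

If the volumes do not tend to zero, we may assume that they are bounded below. Then the Ricci flow at a small fixed time gives such metrics \cite{Si}. If $X$ is a point, we use Theorem~\ref{T:A}(b): the manifolds listed there have metrics with $\sec\geq-1$ and arbitrarily small diameter. Two cases remain.

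\begin{case}[$X$ is a surface]
The construction in Section~\ref{S:two}, with one fixed triangulation, gives standard fibrations whose base orbifold does not depend on $i$. The length surface $X$ is a Gromov--Hausdorff limit of polyhedral surfaces homeomorphic to it \cite{NR}. Smooth one of these, and modify it on small discs and a thin collar. We obtain a fixed orbifold metric $g_X$ on the base, which is a product near the boundary and is within $\varepsilon/4$ of $X$.

On the Seifert part of $M_i$, take the connection metric $p^*g_X+\tau^2\theta^2$. Here the connection form $\theta$ is defined locally up to sign, and is chosen to be the product connection near the boundary. For fixed $i$ and $\tau\to0$, the curvature tensors converge to that of $g_X+dt^2$. Close up each boundary torus with the product of $\Sp^1$ and a non-negatively curved disc of size $O(\tau)$. Taking $\tau=\tau_i$ small enough gives the required metrics.
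\end{case}

\begin{case}[$X$ is a circle or an interval]
If the fiber is $\Sp^2$, then $M_i$ is $\Sp^2\times\Sp^1$, $\Sp^3$, $\RP^3$ or $\RP^3\#\RP^3$. It collapses to $X$ with $\sec\geq0$.

Suppose the fiber is $T^2$ and one cap is a solid torus. Every flat metric on the boundary of a solid torus extends to a non-negatively curved metric with a product collar. Choose a small flat metric on $T^2$ that also extends over the other cap, and insert a product cylinder. Again $M_i$ collapses to $X$ with $\sec\geq0$.

In the remaining cases, $M_i$ or a double cover of it is a torus bundle with monodromy $A_i$. We claim that the spectral radius $\mu_i$ of $A_i$ is bounded. The fibers have diameter $o(1)$, so the fiber group $\ZZ^2$ contains an element $v\neq0$ represented by a loop of length $o(1)$. Some loop $t$ at the same point, of length at most $5D$, projects non-trivially to the base circle. Let $N$ be a positive integer with $N\leq\mu_i-1$ and $N\cdot\operatorname{length}(v)\leq1$. The elements
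\[
v^{k_1}t\,v^{k_2}t\cdots v^{k_n}t,\qquad 0\leq k_j<N,
\]
are pairwise distinct, as one sees by projecting $\ZZ^2$ to the expanding eigendirection of $t$. They have length at most $n(5D+1)$. Volume comparison in the universal cover gives $N\leq e^{2(5D+1)}$, and the claim follows.

Identify the space of unit area flat metrics on $T^2$ with the hyperbolic plane. The translation length of $A_i$ is $2\log\mu_i$. If $X$ is a circle, there is thus an $A_i$-equivariant path $g_s$ of flat metrics, parametrized by the universal cover of $X$, with uniformly bounded velocity and acceleration. We may take an axis, a horocycle or a constant path.

If $X$ is an interval, both caps are $\KI$. The flat metrics that extend over the two caps form the axes of two reflections whose product is $A_i$. The distance between these axes is $\log\mu_i$. Join them by a path $g_s$, $s\in X$, with uniformly bounded velocity and acceleration, that is constant near the ends.

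In either case, the metric $ds^2+\tau^2g_s$ on $M_i$ has curvature bounded independently of $i$ and $\tau$. It converges to $X$ as $\tau\to0$.
\end{case}

This proves Theorem~\ref{T:D}. \hfill$\square$

\end{document}
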